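\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\la\lambda
\let\al\alpha
\let\ga\gamma
\let\si\sigma
\let\om\omega
\let\Om\Omega
\let\phi\varphi
\let\ox\otimes
\let\leq\leqslant
\let\geq\geqslant
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bla}{{\boldsymbol\la}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Verlinde numbers and $p$-hypergeometric solutions]
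{Verlinde numbers and $p$-hypergeometric solutions of KZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{KZ equations; $p$-hypergeometric solutions; conformal blocks; Verlinde formula; Cartier map}
\subjclass[2020]{32G34 (17B67, 14G17, 33C60, 81T40)}

\begin{abstract}
The KZ equations with parameter $\kappa$ have polynomial solutions modulo a prime $p$,
which are coefficients of the integrand of the complex hypergeometric solutions.
The number of independent solutions of this kind has been computed in several cases for $\mathfrak{sl}_2$.

We consider an arbitrary simple Lie algebra and attach to $\kappa\in\F_p^\times$ an integer level $\ell$.
In the simply laced case $\ell+h^\vee=\lceil p/M\rceil$, where $M$ is the least positive residue of $1/\kappa$.
For highest weights of level at most $\ell$ we prove that the number of independent
$p$-hypergeometric solutions is the Verlinde number of level $\ell$.
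For solutions with values in invariants, the Cartier map sends the KZ bundle onto the Frobenius pullback
of the bundle of conformal blocks of level $\ell$.
The prime has to exceed a bound that depends on the individual tensor factors but not on their number,
so the dimension of the integrals may be arbitrarily large compared with $p$.
\end{abstract}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

Conformal blocks of the WZW model satisfy the Knizhnik--Zamolodchikov (KZ) equations \cite{KZ},
and their number is given by the Verlinde formula \cite{TUY,Be}.
Schechtman and Varchenko solved the KZ equations by hypergeometric integrals \cite{SV1}.
Later they observed that certain coefficients of the integrand solve the equations modulo a prime $p$ \cite{SV2}.
These are the $p$-hypergeometric solutions.

Varchenko \cite{V} asked how many of them are independent and what this number means.
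He answered the question for tensor powers of the vector representation of $\mathfrak{sl}_2$,
when $\kappa$ is a prime, the pair $(p,\kappa)$ is of type 1, and the weight of the singular vectors is $-1$ modulo $\kappa$.
There the number is a binomial coefficient, which is also the dimension of a space of square integrable forms.
One-dimensional integrals are treated in \cite{SlV,VV}, and the values $\kappa=\pm2$ in \cite{BMV}.
All these papers concern $\mathfrak{sl}_2$.

In this paper we give an answer for every simple Lie algebra, in the range of weights that occurs in conformal field theory.
The number is a Verlinde number.
Its level $\ell$ is in general not $\kappa-h^\vee$; it is read off from the size of the residue of $1/\kappa$ modulo $p$.
For solutions with values in invariants we also find all linear relations among them.
They are the algebraic equations of Feigin, Schechtman and Varchenko \cite{FSV} for conformal blocks of level $\ell$,
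written at the point $(z_1^p,\dots,z_n^p)$.

Over $\C$, conformal blocks are square integrable hypergeometric forms by the work of Ramadas \cite{R} and Belkale \cite{B},
see also \cite{LV}. The Hodge filtration of the KZ bundle is studied in \cite{BFM}.
By the theorem of Deligne and Illusie \cite{DI}, Hodge theory governs the Cartier map
as long as the dimension $r$ of the integrals is less than $p$.
Here $p$ is fixed while $n$ and $r$ grow without bound.
We use \cite{DI} only for the integrals attached to a single tensor factor, and this gives a lower bound for the number of solutions.
The matching upper bound is algebraic. It rests on the fact that the Cartier image of the integrand is again a logarithmic form.

We do not treat weights of level greater than $\ell$, such as those in \cite{V},
and we do not count the solutions that are not $p$-hypergeometric.

Section \ref{sec 2} contains the definitions. The main result, Theorem \ref{main}, is stated in Section \ref{sec 3}.
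Section \ref{sec 4} collects facts on logarithmic forms.
The upper bound is proved in Section \ref{sec 5} and the lower bound in Section \ref{sec 6}.

\section{KZ equations modulo $p$}\label{sec 2}

\subsection{The equations}

Let $\g$ be a simple Lie algebra with simple roots $\al_i$, Chevalley generators $e_i,f_i$, and highest root $\theta$.
Let $\n$ be the subalgebra generated by the $f_i$, and let $G$ be the simply connected group.
We normalize the invariant form by $(\theta,\theta)=2$.
Let $\rho$ be half the sum of the positive roots, $h^\vee=(\rho,\theta)+1$ the dual Coxeter number,
and $d\in\{1,2,3\}$ the ratio of the squared lengths of long and short roots.
The \emph{level} of a dominant weight $\la$ is $(\la,\theta)$.

For dominant weights $\bla=(\la_1,\dots,\la_n)$ let $V=V_{\la_1}\ox\dots\ox V_{\la_n}$ be the product of the irreducible modules,
with highest vectors $v_j\in V_{\la_j}$. Let $\Om\in\g\ox\g$ be the Casimir element.
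We write the KZ equations in the gauge
\begin{equation}\label{KZ}
\kappa\,\frac{\partial I}{\partial z_j}=\sum_{k\ne j}\frac{\Om_{jk}-(\la_j,\la_k)}{z_j-z_k}\,I,
\qquad j=1,\dots,n,
\end{equation}
where $I(z)$ takes values in the space $\Sing V[\mu]$ of singular vectors of weight $\mu$.

\subsection{Master function and weight function}

Write $\sum_j\la_j-\mu=\al_{c(1)}+\dots+\al_{c(r)}$ and introduce variables $t_1,\dots,t_r$.
We call $c(a)$ the color of $t_a$, and we order the variables so that $c$ is nondecreasing.
A function is \emph{symmetric} if it is invariant under the permutations of the variables that preserve colors.
Put
\[
\Phi(t,z)=\prod_{a<b}(t_a-t_b)^{(\al_{c(a)},\al_{c(b)})}\prod_{a,j}(t_a-z_j)^{-(\la_j,\al_{c(a)})}.
\]
If $M$ is a multiple of $d$, then $\Phi^M$ is a symmetric rational function with integer coefficients.

A \emph{word} is a formal expression $\xi=\xi_1\ox\dots\ox\xi_n$ of weight $\mu$, where $\xi_j=f_{i_1}\cdots f_{i_k}v_j$.
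Let $\tilde V[\mu]$ be the space with the words as a basis. It maps onto $V[\mu]$.
Assign the variables bijectively to the letters of $\xi$, respecting colors.
If $\xi_j$ receives $t_{a_1},\dots,t_{a_k}$, attach to it the factor
\[
\frac1{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z_j)}\,.
\]
Let $W_\xi(t,z)$ be the product of these factors over $j$, summed over all assignments.
The weight function is $W=\sum_\xi W_\xi\,\xi$, with values in $V[\mu]$.
For a functional $\phi$ on $\tilde V[\mu]$ or on $V[\mu]$ put $W_\phi=\sum_\xi\phi(\xi)W_\xi$.

By \cite{SV1}, the integrals of $\Phi^{1/\kappa}W\,dt$ over horizontal families of cycles
are solutions of \eqref{KZ} with values in $\Sing V[\mu]$. Here $dt=dt_1\wedge\dots\wedge dt_r$.

\subsection{The prime $p$}\label{sec p0}

Fix a finite set $\mc L$ of dominant weights that contains the fundamental weights.
All the $\la_j$ will be taken from $\mc L$, with repetitions allowed.
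Choose $p_0(\mc L)$ so that every prime $p>p_0(\mc L)$ has the following properties for all $\la\in\mc L$.
Here $h$ is the Coxeter number.
\begin{enumerate}
\item[(P1)] The prime $p$ is greater than $2h$, than $2d(\la,\theta)$,
and than the height of $\la-\tau$ for every weight $\tau$ of $V_\la$.
\item[(P2)] Modulo $p$, the Lie algebra $\n$ is defined by the Serre relations.
The module $V_\la$ stays irreducible, and as an $\n$-module it is defined by the relations $f_i^{\langle\la,\al_i^\vee\rangle+1}v=0$.
\item[(P3)] For all integers $k_0,k_i\geq1$, reduction modulo $p$ preserves the dimensions of the weight spaces of
$V_\la/(e_\theta^{k_0}V_\la+\sum_if_i^{k_i}V_\la)$.
\end{enumerate}
These conditions involve only the ranks of finitely many integer matrices, so such a bound exists and can be computed.
From now on $p>p_0(\mc L)$, and $V$ is taken modulo $p$ unless we say otherwise.

\subsection{$p$-hypergeometric solutions and the Cartier map}

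Let $\kappa\in\F_p^\times$. Let $M$ be the least positive multiple of $d$ with
\[
M\kappa\equiv1\pmod p.
\]
Multiply $\Phi^M$ by $p$-th powers of the differences $t_a-t_b$ and $t_a-z_j$,
so that the result $\Phi_p$ and the product $\Phi_pW$ are polynomials.
Following \cite{SV2}, we define the \emph{$p$-hypergeometric solutions} as the coefficients of the monomials
$t_1^{l_1p-1}\cdots t_r^{l_rp-1}$ in $\Phi_pW$.
They are polynomials in $z$ with values in $V[\mu]$.
Let $\mc M$ be the module that they generate over $\F_p[z^p]=\F_p[z_1^p,\dots,z_n^p]$.
That they solve \eqref{KZ} in our setting is seen again in Section \ref{sec rel}.

A rational function $F(t)$ over a field $K$ of characteristic $p$ has a unique expansion
$F=\sum_{0\leq k_a<p}t_1^{k_1}\cdots t_r^{k_r}F_k(t_1^p,\dots,t_r^p)$.
Put $CF=F_{(p-1,\dots,p-1)}(t)$.
On top forms $F\,dt$ this is the Cartier operator relative to $K$.
It commutes with changes of coordinates and with residues.
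Take $K=\F_p(z)$ and define the \emph{Cartier map}
\[
\mc C:V[\mu]^*\ox K\to K(t),\qquad v\mapsto C(\Phi^MW_v).
\]
The function $\mc Cv$ is symmetric, and its poles lie on the hyperplanes $t_a=t_b$ and $t_a=z_j^p$.
Denote the rank of $\mc C$ by $N_p(\bla;\mu)$.

The $p$-hypergeometric solutions are the coefficients of $C(\Phi_pW)$,
and this function is $C(\Phi^MW)$ times a nonzero polynomial in $t$ and $z^p$.
Hence they span a $K$-vector space of dimension $N_p(\bla;\mu)$.
Solutions of \eqref{KZ} that are independent over $\F_p(z^p)$ are independent over $K$.
So $N_p(\bla;\mu)$ is the rank of $\mc M$.

\section{Conformal blocks of level $\ell$}\label{sec 3}

\subsection{The level}

We assume that $M\ne d$, which excludes one value of $\kappa$. Put
\begin{equation}\label{ell}
x=\frac Mp,\qquad \ell=\Big\lceil\frac pM\Big\rceil-h^\vee.
\end{equation}
We only need the case $\ell\geq0$. Then $1<M<p$, so $p/M$ is not an integer and
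\begin{equation}\label{x}
x\,(\ell+h^\vee-1)<1<x\,(\ell+h^\vee).
\end{equation}
Let $P_\ell$ be the set of dominant weights of level at most $\ell$.

\subsection{Verlinde numbers}

For $\nu,\la,\si\in P_\ell$ let $N_{\nu\la}^\si$ be the fusion coefficient of level $\ell$,
that is, the dimension of the space of complex conformal blocks at three points. By \cite{FF},
\begin{equation}\label{fus}
N_{\nu\la}^\si=\dim\Big(V_\la\Big/\Big(e_\theta^{\,\ell+1-(\nu,\theta)}V_\la+\sum_if_i^{\langle\nu,\al_i^\vee\rangle+1}V_\la\Big)\Big)[\si-\nu].
\end{equation}
The \emph{Verlinde number} is
\[
N_\ell(\bla;\mu)=\sum_{\nu_2,\dots,\nu_{n-1}\in P_\ell}N_{\la_1\la_2}^{\nu_2}N_{\nu_2\la_3}^{\nu_3}\cdots N_{\nu_{n-1}\la_n}^{\mu}
=\sum_{\si\in P_\ell}S_{0\si}\overline{S_{\mu\si}}\prod_{j=1}^n\frac{S_{\la_j\si}}{S_{0\si}}\,,
\]
where $S$ is the Kac--Peterson matrix of level $\ell$, see \cite{Be}.

For distinct elements $y_1,\dots,y_n$ of a field put $f_\theta(w)=\sum_jf_\theta^{(j)}/(w-y_j)$,
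where $f_\theta^{(j)}$ acts in the $j$-th factor of $V$. Define
\begin{equation}\label{B}
B_\ell(\bla;y)=\{\phi\in(V^*)^G\mid\phi\circ f_\theta(w)^{\ell+1}=0\ \text{identically in }w\}.
\end{equation}
Over $\C$ this is the space of conformal blocks of level $\ell$, see \cite{FSV,Be}.
We use the same definition in characteristic $p$.

\subsection{Main Theorem}

\begin{thm}\label{main}
Let $p>p_0(\mc L)$ and $\kappa\in\F_p^\times$, with $M\neq d$. Let $\ell$ be given by \eqref{ell}.
Let $n\geq2$ be arbitrary, let $\la_1,\dots,\la_n\in\mc L\cap P_\ell$, and let $\mu\in P_\ell$.
\begin{enumerate}
\item[(i)] The module of $p$-hypergeometric solutions with values in $\Sing V[\mu]$ has rank $N_\ell(\bla;\mu)$.
\item[(ii)] If $\mu=0$, then the image of the Cartier map is
\[
\{\,W_\phi(t,z^p)\mid\phi\in B_\ell(\bla;z_1^p,\dots,z_n^p)\,\}.
\]
Thus the span of the $p$-hypergeometric solutions over $\F_p(z)$ is canonically dual to the space
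of conformal blocks of level $\ell$ at the point $z^p$.
\end{enumerate}
\end{thm}

The proof is completed in Section \ref{sec proof}.

\begin{cor}
Let $\kappa=k+h^\vee$ for an integer $k\geq0$. Let $p>p_0(\mc L)$ satisfy $p\equiv-1\pmod{d\kappa}$ and $p>d\kappa$.
Then for $\la_j\in\mc L\cap P_k$, $\mu\in P_k$, and every $n\geq2$,
the number of independent $p$-hypergeometric solutions equals the dimension of the space of complex conformal blocks of level $k$.
\end{cor}

\begin{proof}
We have $M=(p+1)/\kappa>d$ and $p/M=\kappa-1/M$. Hence $\ell=k$.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_2$, let all factors be two-dimensional, and let $1<M<p/2$.
For a prime $\kappa$ this corresponds to the pairs of type 2, which are left aside in \cite{V}.
Put $m=\lceil p/M\rceil$. The number of independent $p$-hypergeometric solutions with values in invariants is
\[
\frac2m\sum_{j=1}^{m-1}\sin^2\frac{\pi j}m\,\Big(2\cos\frac{\pi j}m\Big)^n.
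\]
\end{example}

\begin{example}
Let $\g$ be of type $G_2$ and let all factors be seven-dimensional. If $p/5<M<p/4$, then $\ell=1$.
For $n=2,3,4,\dots$ the numbers of independent $p$-hypergeometric solutions with values in invariants
are the Fibonacci numbers $1,1,2,3,5,\dots$
\end{example}

\section{Logarithmic forms}\label{s4}\label{sec 4}

\subsection{Boundary divisors}

Let $Y$ be the space of stable rational curves with marked points $z_1,\dots,z_n,\infty,t_1,\dots,t_r$, the points $z_j$ being fixed.
It is a smooth projective variety of dimension $r$, and its boundary $D$ has normal crossings.
The components of $D$ are labeled by nonempty subsets $A\subset\{1,\dots,r\}$:
\begin{itemize}
\item on $E_A$, where $|A|\geq2$, the variables $t_a$ with $a\in A$ collide;
\item on $E_{A,j}$ they tend to $z_j$;
\item on $E_{A,\infty}$ they tend to $\infty$.
\end{itemize}
The \emph{color} of $A$ is $\ga=\sum_{a\in A}\al_{c(a)}$. Put $Q(\ga)=\frac12|\ga|^2-(\rho,\ga)$.
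The order $e(E)$ of $\Phi$ along a component $E$ is
\begin{equation}\label{e}
\begin{aligned}
e(E_A)&=Q(\ga),\\
e(E_{A,j})&=Q(\ga)-(\la_j,\ga)=\tfrac12\big(|\la_j+\rho-\ga|^2-|\la_j+\rho|^2\big),\\
e(E_{A,\infty})&=\tfrac12\big(|\mu+\rho+\ga|^2-|\mu+\rho|^2\big).
\end{aligned}
\end{equation}

For a rational function $F$ let $\ord_EF$ be the order of $F\,dt$ as a section of $\Om^r_Y(\log D)$.
Thus $\ord_EF\geq1$ means that the form has no pole on $E$.
We call $F$ \emph{logarithmic} if its poles lie in $D$ and $\ord_EF\geq0$ for all $E$.
In local coordinates one sees that $\ord_ECF\geq\lceil\ord_EF/p\rceil$. Therefore
\begin{equation}\label{ordC}
\ord_E\mc Cv\ \geq\ x\,e(E)+\tfrac1p\ord_EW_v.
\end{equation}
On the left side the marked points are the $z_j^p$.

Call $E_A$ \emph{special} if $\ga=(1-\langle\al_k,\al_i^\vee\rangle)\al_i+\al_k$ for some $k\ne i$.
Call $E_{A,j}$ \emph{special} if $\ga=(\langle\la_j,\al_i^\vee\rangle+1)\al_i$.
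In both cases some variables of one color surround a center, and $e(E)=0$.

\subsection{Residues}\label{sec res}

For a word $\xi$ and a symmetric function $F$, assign the variables to the letters of $\xi$.
For each $j$ take the residues at $z_j$ in the variables of $\xi_j$, starting from the letter next to $v_j$.
Denote the result by $\Res_\xi F$. We use the following facts from \cite{SV1}.
They are statements about the combinatorics of iterated residues and hold over $\Z$.
\begin{enumerate}
\item[(F1)] The symmetric logarithmic functions are exactly the functions $W_\phi$ with $\phi\in\tilde V[\mu]^*$,
and $\Res_\xi W_\phi=\phi(\xi)$.
\item[(F2)] The functional $\phi$ kills the Serre relations and the relations $f_i^{\langle\la_j,\al_i^\vee\rangle+1}v_j$
if and only if $W_\phi\,dt$ has no pole on the special divisors.
By (P2) this means that $\phi\in V[\mu]^*$.
The functional kills $\n V$ if the form has no pole on the divisors $E_{A,\infty}$.
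\item[(F3)] A residue at $t_a=t_b$ replaces the two corresponding letters by their commutator.
If a symmetric function satisfies $\ord_{E_{A'}}\geq0$ for all $A'\subset A$,
then its iterated residues along diagonals inside $A$ form a linear function
on the part of weight $\ga$ of the free Lie algebra on the $f_i$.
This function kills the Serre ideal if there is no pole on the special divisors $E_{A'}$.
\end{enumerate}

\section{The upper bound}\label{sec 5}

In this section $\la_j\in\mc L\cap P_\ell$, and $\mu$ is any dominant weight.

\subsection{The Cartier image is logarithmic}

The exponents $x\,e(E)$ can be less than $-1$, so the next statement does not follow from \eqref{ordC} alone.

\begin{prop}\label{log}
For every $v\in V[\mu]^*$ the function $\eta=\mc Cv$ is logarithmic.
\end{prop}

\begin{proof}
We have $e(E_{A,\infty})>0$. By \eqref{ordC} and (F2), the form $\eta\,dt$ has no pole at infinity and no pole on the special divisors.

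Suppose that $\ord_{E_A}\eta=-k<0$, and let $A$ be minimal with this property.
The leading coefficient of $\eta$ along $E_A$ is a nonzero function $g$ of the variables $t_a$, $a\in A$,
with coefficients depending on the other coordinates of $E_A$.
It is translation invariant and homogeneous of degree $1-|A|-k$.
It has nonnegative order along $E_{A'}$ for all proper subsets $A'\subset A$.

Fix $a_0\in A$. We merge the other variables by taking residues, one at a time.
Suppose that we have reached a nonzero function of $m\geq3$ variables.
It is homogeneous of degree $1-m-k$, and its poles are simple and lie on the diagonals.
Choose one of its variables $\tau\ne t_{a_0}$.
The function has nonnegative order where the other $m-1$ variables collide.
By homogeneity it is $O(\tau^{-1-k})$ as $\tau\to\infty$.
Hence it has at least two poles in $\tau$, and one of them is not $t_{a_0}$.
We take the residue at that pole.

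The process ends with two variables: $t_{a_0}$, and one that represents $A\setminus\{a_0\}$.
At each step the merged subset carries a nonzero iterated residue.
By (F3) and (P2) its color is a root.
So the color of $A$ is $\ga=\al+\al_i$, where $\al$ is a positive root and $\al_i$ is simple.

For a positive root $\al$ we have $Q(\al)>-(\rho,\al)\geq1-h^\vee$.
If $(\al,\al_i)<0$, then $\ga$ is itself a root. Otherwise $Q(\ga)=Q(\al)+(\al,\al_i)\geq Q(\al)$.
In both cases $xQ(\ga)>-1$ by \eqref{x}.
Then \eqref{ordC} gives $\ord_{E_A}\eta\geq0$, a contradiction.

Now suppose that $\ord_{E_{A,j}}\eta=-k<0$ with $A$ minimal.
The leading coefficient is homogeneous in the differences between the $t_a$ and the marked point, of degree $-|A|-k$.
As long as at least two variables remain, it is again $O(\tau^{-1-k})$ in each variable $\tau$ and has simple poles.
So it has a pole away from the marked point, and we can merge two variables.
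We end with a single variable, and so the color of $A$ is a positive root $\al$. But then
\[
e(E_{A,j})>-(\la_j+\rho,\al)\geq-(\ell+h^\vee-1).
\]
By \eqref{x} and \eqref{ordC} we get $\ord_{E_{A,j}}\eta\geq0$, a contradiction.
\end{proof}

\subsection{Relations among the solutions}\label{sec rel}

In characteristic zero put
\[
I_\xi(z)=\Res_\xi(\Phi^MW).
\]
This is an integral over a torus. So it is a solution of \eqref{KZ} with parameter $1/M$ and values in $\Sing V[\mu]$.
Such solutions appear in \cite{FV}.
It is a rational function whose denominator is a product of differences $z_j-z_k$, and it can be reduced modulo $p$.

Define $\Theta(z)v\in\tilde V[\mu]^*$ by $(\Theta(z)v)(\xi)=\langle v,I_\xi(z)\rangle$.
The operator $C$ commutes with residues, so Proposition \ref{log} and (F1) give, modulo $p$,
\begin{equation}\label{theta}
\mc Cv=W_{\Theta(z)v}(t,z^p).
\end{equation}
In particular, the $p$-hypergeometric solutions are combinations of the reductions of the $I_\xi$ with coefficients in $\F_p(z^p)$.
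Hence they solve \eqref{KZ} and are singular vectors.

\begin{prop}\label{rel}
If $\mu=0$, then modulo $p$ the image of $\Theta(z)$ lies in $B_\ell(\bla;z^p)$.
\end{prop}

\begin{proof}
Lift $v$ to characteristic zero and put $\phi=\Theta(z)v$.
Logarithmic forms represent the cohomology of $Y\setminus D$ bijectively, and the same holds for each boundary component.
The form $W_\phi\,dt$ is the logarithmic representative of the class of $\Phi^MW_v\,dt$.
The latter form has no pole on the special divisors or at infinity, so neither has $W_\phi\,dt$.
By (F2), $\phi$ is a functional on $V[0]$ that kills $\n V$.
In characteristic zero such a functional is $G$-invariant, and therefore so is its reduction.

From now on we work modulo $p$. Put $m=\ell+1$, and let $A$ have color $m\theta$.
By \eqref{e} we have $e(E_{A,\infty})=m(\ell+h^\vee)$. So \eqref{x} and \eqref{ordC} give
\[
\ord_{E_{A,\infty}}W_\phi(t,z^p)>m.
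\]
Take residues that merge $A$ into $m$ groups, each representing $f_\theta$,
and that send the remaining variables to the marked points according to a word $\xi$.
The element $f_\theta$ is central in $\n$, so by (F3) the result is
$\phi\big(f_\theta(w_1)\cdots f_\theta(w_m)\,\xi\big)$, with $y=z^p$.
Its order at infinity is still greater than $m$.
Hence the coefficient of $w_1^{-2}\cdots w_m^{-2}$ vanishes:
\begin{equation}\label{inf}
\phi\circ\Big(\sum_jz_j^p\,f_\theta^{(j)}\Big)^{\ell+1}=0.
\end{equation}
If there is no subset of color $m\theta$, then $V[m\theta]=0$ and \eqref{inf} holds trivially.

Complex solutions of the KZ equations with values in invariants are covariant under M\"obius transformations.
Put $\tilde z_j=1/(z_j-z_0)$. In the gauge \eqref{KZ} covariance reads
\[
I_\xi(\tilde z)=\pm\prod_j(z_j-z_0)^{a_j}\,I_\xi(z),
\]
where the sign and the integers $a_j$ do not depend on $\xi$.
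This identity reduces modulo $p$, so $\Theta(\tilde z)$ is a scalar multiple of $\Theta(z)$.
Relation \eqref{inf} at the point $\tilde z$ now says that $\phi\circ f_\theta(z_0^p)^{\ell+1}=0$.
Since $z_0$ is an independent variable, $\phi\in B_\ell(\bla;z^p)$.
\end{proof}

\subsection{Dimension of the space of conformal blocks}

The next lemma is the easy half of the factorization theorem of \cite{TUY}.
We check that it holds in characteristic $p$ for all $n$.

\begin{lem}\label{dim}
Let $\nu\in P_\ell$ and $\la_2,\dots,\la_n\in\mc L\cap P_\ell$. For generic $y$,
\[
\dim B_\ell(\nu,\la_2,\dots,\la_n;y)\leq N_\ell(\nu,\la_2,\dots,\la_n;0).
\]
\end{lem}

\begin{proof}
For $n=1$ both sides are $\delta_{\nu,0}$. Let $n\geq2$ and put $\la=\la_2$.
For a dominant weight $\si\leq\nu+\la$ and a positive root $\al$, we have
\[
\langle\si+\rho,\al^\vee\rangle\leq d\,(\ell+h^\vee-1)+d\,(\la,\theta)<\frac{dp}M+\frac p2\leq p,
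\]
by (P1) and $M\geq2d$. So all these weights lie in the lowest alcove.
By the linkage principle \cite[II.5--6]{J}, the modules $V_\nu$ and $V_\si$ are irreducible modulo $p$,
and $V_\nu\ox V_\la$ is a direct sum of modules $V_\si$. Hence
\begin{equation}\label{dec}
(V^*)^G=\bigoplus_\si\Hom_G(V_\nu\ox V_\la,V_\si)\ox\big((V_\si\ox V_{\la_3}\ox\dots\ox V_{\la_n})^*\big)^G.
\end{equation}

Put $y_1=0$ and $y_2=s$. As $s\to0$, the space $B_\ell$ has a limit $B^0$ of the same dimension.
Pass to the limit in \eqref{B} in two ways.
With $w$ fixed, we find that the second factors in \eqref{dec} of an element of $B^0$
lie in $B_\ell(\si,\la_3,\dots,\la_n;0,y_3,\dots,y_n)$.
With $w/s$ fixed, we find, since $\ell+1<p$, that the first factors $\psi$ satisfy
\begin{equation}\label{three}
\psi\circ(f_\theta^a\ox f_\theta^b)=0\qquad\text{for }a+b=\ell+1.
\end{equation}

If $\psi\ne0$, then $f_\theta^{\ell+1}V_\si=0$, and so $\si\in P_\ell$.
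The map $\psi$ is determined by the functional on $V_\la[\si-\nu]$
that sends $u$ to the coefficient of the highest vector in $\psi(v_1\ox u)$.
This functional kills $f_i^{\langle\nu,\al_i^\vee\rangle+1}V_\la$, because that power of $f_i$ kills $v_1$.
By $G$-invariance, \eqref{three} also holds with $e_\theta$ in place of $f_\theta$.
Since $v_1\in e_\theta^{(\nu,\theta)}V_\nu$, the functional kills $e_\theta^{\ell+1-(\nu,\theta)}V_\la$ as well.
By \eqref{fus} and (P3), the maps $\psi$ satisfying \eqref{three} form a space of dimension at most $N_{\nu\la}^\si$.
The lemma follows by induction on $n$.
\end{proof}

\begin{cor}\label{upper}
We have $N_p(\bla;0)\leq\dim B_\ell(\bla;z^p)\leq N_\ell(\bla;0)$. \qed
\end{cor}

\section{The lower bound}\label{sec 6}

\subsection{Leading terms}

As in \cite{V}, we detect independent solutions by their leading terms in $z$.
For weights $\nu,\si$ and $\la\in\mc L$, consider two marked points $z_1=0$ and $z_2=1$ with weights $\nu$ and $\la$,
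and weight $\si$ at infinity. Let $\Phi_{\nu\la}^\si$ be the corresponding master function.
For $u\in V_\la[\si-\nu]^*$ let $W_u$ be the weight function of the single marked point $1$.
Denote by $R_{\nu\la}^\si$ the rank of the map
\begin{equation}\label{el}
u\mapsto C\big((\Phi_{\nu\la}^\si)^MW_u\big).
\end{equation}

\begin{lem}\label{super}
Let $\bla'=(\la_1,\dots,\la_{n-1})$. Then
$N_p(\bla;\mu)\geq\sum_\nu N_p(\bla';\nu)\,R_{\nu\la_n}^\mu$.
\end{lem}

\begin{proof}
For every $\ga$ choose a subset $A$ of color $\ga$, possibly empty.
Substitute $t_a=z_n\tau_a$ for $a\in A$ and let $z_n\to\infty$.
The form $W_v\,dt$ has a finite limit.
The function $\Phi^M$ has a finite nonzero limit after division by a power of $z_n$ that depends only on $\ga$.
Let $\Psi_\ga(v)$ be the product of the two limits.

The operator $C$ commutes with this substitution and with expansion in $z_n^{-1}$.
So the limit of the kernel of $\mc C$ is killed by all the maps $C\Psi_\ga$.
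Hence $N_p(\bla;\mu)$ is at least the rank of $v\mapsto(C\Psi_\ga(v))_\ga$.

Let $v=v'\ox u$, where $u\in V_{\la_n}[\la_n-\delta]^*$.
Then $W_v$ is the sum, over the subsets $A'$ of color $\delta$,
of $W_u$ in the variables of $A'$ times $W_{v'}$ in the other variables.
Such a term tends to zero unless $A'\subset A$.
Indeed, in the rescaled coordinates the variables of $A'\setminus A$ tend to $0$, where $W_u\,d\tau$ has no pole.
Hence $\Psi_\ga(v)=0$ unless $\delta\leq\ga$.

For $\delta=\ga$ only the term $A'=A$ survives.
Then $\Psi_\ga(v)$ is, up to sign, the product of the integrand for $(\bla';\nu)$ and the integrand in \eqref{el},
where $\nu=\mu-\la_n+\ga$ and $\si=\mu$.
So our map is block triangular, and its diagonal blocks have ranks $N_p(\bla';\nu)R_{\nu\la_n}^\mu$.
\end{proof}

\subsection{Square integrable forms}

Fix $\nu,\si\in P_\ell$ and $\la\in\mc L\cap P_\ell$ with $N_{\nu\la}^\si\ne0$, and write $\Phi=\Phi_{\nu\la}^\si$.
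The number $r$ of variables is now the height of $\la-(\si-\nu)$. Thus $r<p$ by \eqref{fus} and (P1).
The variety $Y$ is $Y_r=\overline{M}_{0,r+3}$, which is defined over $\Z$.
Let $D_0\subset D$ be the sum of the components on which variables tend to $0$.
Let $D_{\rm fin}$ be the sum of all components other than those at infinity.

Over any field, let $\Gamma$ be the space of symmetric functions $\eta$ with poles in $D$ such that
\begin{equation}\label{Gam}
\ord_E\eta>x\,e(E)\quad\text{for }E\subset D_{\rm fin},\qquad\ord_E\eta\geq x\,e(E)\quad\text{otherwise}.
\end{equation}
With all inequalities strict, these are the conditions for $\Phi^{-x}\eta\,dt$ to be square integrable.
For $x=1/(\ell+h^\vee)$ the next lemma is due to Ramadas \cite{R} and Belkale \cite{B}.
We need it on the whole interval \eqref{x}.

\begin{lem}\label{ram}
The dimension of $\Gamma$ over $\F_p$ is at least $N_{\nu\la}^\si$.
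\end{lem}

\begin{proof}
The space $\Gamma$ is an isotypic part of the space of sections of a line bundle on $Y_r$, for a group of order prime to $p$.
By semicontinuity it suffices to prove the lemma over $\C$.

Take a conformal block of the integrable modules of level $\ell$ with highest weights $\nu,\la$ at $0,1$ and the dual of $\si$ at infinity.
Let $\eta$ be the correlation function of the currents $f_{c(1)}(t_1),\dots,f_{c(r)}(t_r)$ and the extremal vectors.
It is symmetric, and it determines the block. We show that $\eta\in\Gamma$.

Suppose that a weight $\tau$ occurs in degree $k$ in the integrable module of level $\ell$ with highest weight $\pi$.
Then $|\tau|^2-|\pi|^2\leq2\ell k$ by \cite[Proposition 11.4]{K}.
Also $\tau$ is a weight of $V_\pi$ plus at most $k$ roots, so $(\tau-\pi,\rho)\leq(h^\vee-1)k$. Hence
\begin{equation}\label{cas}
\tfrac12\big(|\tau+\rho|^2-|\pi+\rho|^2\big)\leq(\ell+h^\vee-1)\,k.
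\end{equation}
If $k=0$ and $\tau\ne\pi$, the left side is negative.

Let $E$ be a divisor of color $\ga$ at one of the points $0,1,\infty$, and put $k=\ord_E\eta$.
By the operator product expansion, the weight $\nu-\ga$, $\la-\ga$ or $\si+\ga$, respectively,
occurs in degree $k$ in the module at that point.
Now \eqref{e}, \eqref{cas} and \eqref{x} give $k>x\,e(E)$.

Let $E=E_A$, and put $k=\ord_E\eta+1$. Then $-\ga$ occurs in degree $k$ in the vacuum module.
If $k=1$, then $\ga$ is a nonsimple positive root, and $Q(\ga)<0=k-1$.
Let $k\geq2$ and put $m=\min(k,\ell)$.
We have $|\ga|^2\leq2\ell k$, and $|\ga|^2\leq2k^2$ because $\ga$ is a sum of at most $k$ roots.
So $Q(\ga)\leq km-(\rho,\ga)$.
If $h^\vee\geq3$, then $km\leq(k-1)(m+2)$.
If $h^\vee=2$, then $(\rho,\ga)\geq1$ and $km-1\leq(k-1)(m+1)$.
In both cases $Q(\ga)\leq(k-1)(\ell+h^\vee-1)$, and so $x\,Q(\ga)<k-1$.
\end{proof}

\subsection{Surjectivity for one tensor factor}

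\begin{lem}\label{van}
Over any field, $H^q(Y_r,\Om^i(\log D))=0$ for $q>0$,
and $H^q(Y_r,\Om^i(\log D)(-D_0))=0$ unless $(i,q)=(r,0)$.
\end{lem}

\begin{proof}
The map $\pi:Y_r\to Y_{r-1}$ that forgets $t_r$ is the universal curve.
The sheaf $\Om^i(\log D)$ is an extension of $\pi^*\Om^{i-1}(\log D)\ox\om_{\log}$ by $\pi^*\Om^i(\log D)$,
where $\om_{\log}$ is the relative dualizing sheaf twisted by all the sections.
Also $D_0=\pi^*D_0+s_0$, where $s_0$ is the section $t_r=0$.
We have $R\pi_*\mc O=\mc O$ and $R\pi_*\mc O(-s_0)=0$.
Residues along the sections show that $R\pi_*\om_{\log}$ and $R\pi_*\om_{\log}(-s_0)$ are trivial bundles in degree zero.
Both statements follow by induction on $r$.
\end{proof}

We use the theorem of Deligne and Illusie in the following form, see \cite[4.2]{DI} and \cite[Lemma 3.3]{H}.
Let $(Y,D)$ be a smooth projective variety over $\F_p$ with a simple normal crossings divisor.
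Assume that the pair lifts modulo $p^2$ and that $\dim Y<p$.
Let $Z$ be an integral divisor supported on $D$. Then in the derived category
\begin{equation}\label{DI}
{\rm Fr}_*\big(\Om^\bullet(\log D)(-Z)\big)\simeq\bigoplus_i\Om^i(\log D)(-\lceil Z/p\rceil)[-i],
\end{equation}
and the induced map on cohomology sheaves is the Cartier operator.

\begin{prop}\label{onto}
The image of the map \eqref{el} contains $\Gamma$. Hence $R_{\nu\la}^\si\geq N_{\nu\la}^\si$.
\end{prop}

\begin{proof}
Consider the complexes
\[
\mc K=\Om^\bullet(\log D)(-\operatorname{div}\Phi^M-D_{\rm fin})\ \subset\
\mc K_0=\Om^\bullet(\log D)(-\operatorname{div}\Phi^M-D_0)
\]
with the usual differential.
For $Z=\operatorname{div}\Phi^M+D_{\rm fin}$, the sections of $\Om^r(\log D)(-\lceil Z/p\rceil)$ are the forms that satisfy \eqref{Gam}.
By \eqref{DI}, every $\eta\in\Gamma$ is the Cartier image of a class in $\mathbb H^r(Y_r,\mc K)$.
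Since $r<p$, we may average this class over the permutations that preserve colors, with the sign character.

Multiplication by $\Phi^M$ identifies the terms of $\mc K_0$ with the sheaves $\Om^i(\log D)(-D_0)$.
By Lemma \ref{van}, the image of our class in $\mathbb H^r(Y_r,\mc K_0)$ is represented by a unique global form $\Phi^MF\,dt$.
Here $F$ is symmetric and logarithmic, and $F\,dt$ has no pole on $D_0$. We have $\eta=C(\Phi^MF)$.
By (F1), $F=W_u$ for a functional $u$ on the words attached to the point $1$.
By (F2) it remains to show that $F\,dt$ has no pole on a special divisor $E\not\subset D_0$.

Since $e(E)=0$, the residue along $E$ is a map from $\mc K_0$ to a complex on $E$, and this map kills $\mc K$.
The terms of the complex on $E$ are isomorphic to $\Om_E^i(\log)(-D_0)$.
So the residue of $\Phi^MF\,dt$ is zero in the hypercohomology of that complex.

Let $m$ be the number of variables of one color that surround the center of $E$.
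Then $E=Y_{m-1}\times Y_{r-m}$, and $D_0$ restricts to the pullback of $D_0$ from the second factor.
The residue is skew-symmetric under the group $S_m$ that permutes these variables.

For $m$ variables of one color and one center, the skew-symmetric logarithmic forms on the affine space
form the chain complex of a one-dimensional Lie algebra with coefficients in its free module \cite{SV1}.
They are spanned by the product of the $m$ logarithmic differentials at the center and by its contraction with the Euler field.
Hence $Y_{m-1}$ has no skew-symmetric logarithmic forms below the top degree.
By Lemma \ref{van} and the K\"unneth formula, the skew-symmetric part of $H^q(E,\Om^i_E(\log)(-D_0))$ vanishes unless $(i,q)=(r-1,0)$.
So a skew-symmetric top form on $E$ that is zero in hypercohomology is zero.
Thus $F\,dt$ has no residue on $E$, and $u\in V_\la[\si-\nu]^*$.

The last assertion follows from Lemma \ref{ram}.
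\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec proof}

Lemma \ref{super} and Proposition \ref{onto} give
\begin{equation}\label{rec}
N_p(\bla;\mu)\geq\sum_{\nu\in P_\ell}N_p(\bla';\nu)\,N_{\nu\la_n}^\mu
\end{equation}
for all $\mu\in P_\ell$. Since $N_p(\la_1;\la_1)=1$, induction on $n$ gives
\begin{equation}\label{lower}
N_p(\bla;\mu)\geq N_\ell(\bla;\mu).
\end{equation}
For $\mu=0$, comparison with Corollary \ref{upper} shows that
\[
N_p(\bla;0)=\dim B_\ell(\bla;z^p)=N_\ell(\bla;0).
\]
Together with \eqref{theta} and Proposition \ref{rel}, this proves part (ii), and part (i) for $\mu=0$.

We prove part (i) in general by induction on $(\mu,\rho)$, for all $\bla$ at once.
If $\mu\ne0$, choose a fundamental weight $\varpi$ such that $\si=\mu-\varpi$ is dominant.
Then $\si$, $\varpi$ and the dual weight $\varpi^*$ lie in $P_\ell$, and $\varpi^*\in\mc L$.
Add $\varpi^*$ to $\bla$ as a last weight. By \eqref{rec} and \eqref{lower},
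\[
N_p(\bla,\varpi^*;\si)\geq\sum_{\nu\in P_\ell}N_p(\bla;\nu)N_{\nu\varpi^*}^\si
\geq\sum_{\nu\in P_\ell}N_\ell(\bla;\nu)N_{\nu\varpi^*}^\si=N_\ell(\bla,\varpi^*;\si).
\]
The two ends are equal by the induction hypothesis.
The coefficient of the term $\nu=\mu$ is $N_{\mu\varpi^*}^\si=N_{\si\varpi}^\mu=1$.
Hence $N_p(\bla;\mu)=N_\ell(\bla;\mu)$. Theorem \ref{main} is proved.

\end{document}
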